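\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\prf}{\noindent\textit{Proof: }}
\newcommand{\prfe}{\hspace*{\fill}$\Box$\par\smallskip}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\LM}{LM$_{\mathrm{ret}}$}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{The Point Limit of the Lorentz Electron in the Absence of Incoming Radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

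\begin{abstract}
We consider Lorentz's relativistically rigid, non-rotating charge, moving in its own retarded field and in a decaying external field of arbitrary strength. We show that global solutions exist for small radius and that, as the radius tends to zero at fixed charge and renormalized mass, their limits are exactly the non-runaway solutions of the Lorentz-Dirac equation. We also derive Dirac's equations for $N$ interacting charges in the regime of small deflections.
\end{abstract}

\section{Introduction and main results}\label{introduction}

The Lorentz-Dirac equation (LD) is the classical law of motion of a point charge which feels the recoil of its own radiation \cite{D}. In Gaussian units, with $c=1$ and signature $(-,+,+,+)$, it reads
\begin{equation}\label{LD}
m\dot u^{\mu}=q\,F_{\ext}^{\mu\nu}(z)u_{\nu}+\tfrac23q^{2}\big(\ddot u^{\mu}-(\dot u\cdot\dot u)u^{\mu}\big),\qquad u=\dot z .
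\end{equation}
Here $z(\tau)$ is the world line, parametrized by proper time, $q$ is the charge, $m>0$ the mass and $F_{\ext}$ the external field.

The field of a point charge is infinite on its world line, so (\ref{LD}) does not follow from the Maxwell equations and the Lorentz force law. It is traditionally justified by giving the charge a radius $R$ and letting $R\to0$ while the bare mass tends to $-\infty$. This argument expands the self-force along a world line which is \textit{assumed} to be smooth uniformly in $R$. It leaves open whether the extended charge has such motions, and whether its motions converge. The purpose of this paper is to answer both questions.

We use the covariant model of Lorentz and Fermi \cite{L,F}, see also \cite{N,Y}. The charge is spherical in its rest frame and does not rotate. Its \textit{state} is a pair $g=(z,\Lambda)$, where $z\in\RR^{4}$ is the centre and $\Lambda=(e_{0},e_{1},e_{2},e_{3})\in SO^{+}(1,3)$ is the rest frame. The state evolves by Fermi-Walker transport,
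\begin{equation}\label{frame}
\dot z=e_{0},\qquad \dot e_{0}=a_{k}e_{k},\qquad \dot e_{k}=a_{k}e_{0}.
\end{equation}
(The indices $k,l$ run over $1,2,3$ and are summed when repeated.) A motion is thus determined by $g(0)$ and by the proper acceleration $a\in C^{0}(\RR;\RR^{3})$. The material point with label $\xi\in\RR^{3}$, $|\xi|<R$, has the world line
\begin{equation}\label{body}
Z(\tau,\xi)=z(\tau)+\xi_{k}e_{k}(\tau),\qquad \partial_{\tau}Z=(1+a\cdot\xi)\,e_{0}.
\end{equation}
In particular rigid motion requires $R|a|<1$.

Fix a radial function $\varphi\geq0$ in $C_{0}^{\infty}(\{|\xi|<1\})$ with integral one, and put $\varphi_{R}(\xi)=R^{-3}\varphi(\xi/R)$. The current vanishes outside the world tube swept out by $Z$, and inside it is given by $j(Z(\tau,\xi))=q\varphi_{R}(\xi)e_{0}(\tau)$. Its retarded field is
\begin{equation}\label{ret}
F_{\ret}=dA_{\ret},\qquad A_{\ret}(t,\mathbf{x})=\int\frac{d\mathbf{x}'}{|\mathbf{x}-\mathbf{x}'|}\,j(t-|\mathbf{x}-\mathbf{x}'|,\mathbf{x}').
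\end{equation}
Writing $F(v,v')=F_{\mu\nu}v^{\mu}v'^{\nu}$, the equation of motion is
\begin{equation}\label{motion}
m_{b}\,a_{k}=q\int d\xi\,\varphi_{R}(\xi)(1+a\cdot\xi)\,(F_{\ret}+F_{\ext})\big|_{Z(\tau,\xi)}(e_{k},e_{0}).
\end{equation}
The volume element in the tube is $(1+a\cdot\xi)\,d\tau d\xi$. Hence (\ref{motion}) says that the bare momentum $m_{b}e_{0}$ changes by the space-time integral of the Lorentz force density. The bare mass is fixed by the renormalization condition
\begin{equation}\label{renorm}
m_{b}=m-\frac{q^{2}U}{R},\qquad U=\frac12\iint\frac{\varphi(\xi)\varphi(\xi')}{|\xi-\xi'|}\,d\xi d\xi'.
\end{equation}
We call (\ref{frame})--(\ref{renorm}) the \textit{retarded Lorentz model}, abbreviated \LM. The numbers $q$ and $m$ do not depend on $R$. For a single charge we choose units in which $q=1$ and $m=2/3$.

The Cauchy problem is a poor starting point for the limit $R\to0$. The force in (\ref{motion}) samples the field on a slice which tilts with the unknown velocity. Moreover, for small $R$ even the linearized equation has exponentially growing solutions.

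We follow instead the idea which Calogero \cite{C} used for the Vlasov-Maxwell system. Incoming radiation is excluded by taking the retarded field from the outset, and data are prescribed for the matter only. The solution is then constructed on the whole time axis at once, in a norm which encodes its decay. In our setting this has a further advantage. On the whole axis the linearized self-force need only be inverted at real frequencies, and this can be done uniformly in $R$ in spite of the instability.

Following Dirac, we call a solution of LD \textit{physical} if it is defined for all $\tau\in\RR$ and $a(\tau)\to0$ as $\tau\to+\infty$. We call a solution of \LM{} physical if it has the same two properties and $R\|a\|_{\infty}\leq\varepsilon$. Here $\varepsilon\in(0,\frac14]$ depends only on $\varphi$ and is fixed in proposition \ref{apriori}. The last condition is the rigidity constraint with a smaller constant; it allows accelerations of order $1/R$.

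\begin{Theorem}\label{main}
Let $F_{\ext}$ be a $C^{2}$ two-form on $\RR^{4}$ whose derivatives of order $n$ satisfy
\begin{equation}\label{decay}
|D^{n}F_{\ext}(t,\mathbf{x})|\leq M(1+|t|)^{-2-n},\qquad n=0,1,2,
\end{equation}
where $M$ is arbitrary. Let $g^{\ini}=(z^{\ini},\Lambda^{\ini})$ be any state and consider solutions with $g(0)=g^{\ini}$. There are constants $R_{0},C_{*}>0$, depending on $\varphi$, $M$ and $g^{\ini}$, with the following properties.
\begin{itemize}
\item[(i)] For $0<R\leq R_{0}$, \LM{} has a physical solution. Every physical solution $a^{R}$ satisfies $|a^{R}(\tau)|\leq C_{*}(1+|\tau|)^{-2}$.
\item[(ii)] Every sequence of physical solutions with $R\to0$ has a subsequence along which
\[
\sup_{\tau\in\RR}\,(1+|\tau|)^{2}|a^{R}(\tau)-a^{0}(\tau)|\to0,
\]
where $a^{0}$ is a physical solution of LD.
\item[(iii)] Assume either that $M$ is small, depending on $\varphi$ and $g^{\ini}$, or that the time coordinate $t^{\ini}$ of $z^{\ini}$ is large, depending on $\varphi$, $M$ and an upper bound for $|\Lambda^{\ini}|$. Then $a^{R}$ and $a^{0}$ are unique and
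\begin{equation}\label{rate}
|a^{R}(\tau)-a^{0}(\tau)|\leq C_{*}R\,(1+|\tau|)^{-2},\qquad\tau\in\RR .
\end{equation}
\end{itemize}
Moreover, every physical solution of LD is the limit of physical solutions of \LM, with the rate (\ref{rate}).
\end{Theorem}

By lemma \ref{kinematics} below, (\ref{rate}) gives $|\Lambda^{R}-\Lambda^{0}|\leq C_{*}R$ and $|z^{R}-z^{0}|\leq C_{*}R|\tau|$. Scattering by fields which decay in space rather than in time, such as the field of a fixed nucleus, is treated in corollary \ref{static}.

Our second result concerns an isolated system of $N$ charges $q_{i}\neq0$ with masses $m_{i}>0$. Each charge obeys (\ref{motion}), (\ref{renorm}), with $F_{\ext}$ replaced by the sum of the retarded fields of the others. By the system with $R=0$ we mean Dirac's equations: each charge obeys (\ref{LD}) in the retarded Li\'enard-Wiechert fields of the others.

\begin{Theorem}\label{several}
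Let $(z_{i}^{\ini},\Lambda_{i}^{\ini})$, $i=1,\dots,N$, be states with four-velocities $u_{i}^{\ini}$. Assume that the lines $z_{i}^{\ini}+\RR u_{i}^{\ini}$ are pairwise disjoint and non-parallel. There are positive constants $K,d_{0},R_{0},C_{*}$ such that for $d\geq d_{0}$ and $0\leq R\leq R_{0}$ the system has exactly one solution with $g_{i}(0)=(d\,z_{i}^{\ini},\Lambda_{i}^{\ini})$ whose accelerations are Lipschitz and satisfy
\begin{equation}\label{class}
|a_{i}(\tau)|\leq K(d+|\tau|)^{-2},\qquad|\dot a_{i}(\tau)|\leq K(d+|\tau|)^{-3}\quad\text{a.e.}
\end{equation}
These solutions satisfy $|a_{i}^{R}(\tau)-a_{i}^{0}(\tau)|\leq C_{*}R(d+|\tau|)^{-2}$ for all $\tau\in\RR$.
\end{Theorem}

Let us state the limits of these results. Spin is not included. Theorem \ref{several}, unlike theorem \ref{main}, is restricted to small deflections. No stability is claimed: the solutions are selected by a condition at $\tau=+\infty$, as in Dirac's theory.

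Section \ref{preliminary} contains the representation formulae for the retarded field. The expansion of the self-force, the \textit{a priori} estimate and the uniqueness statement are in section \ref{estimates}. Existence and convergence are proved in section \ref{existence}, and two lemmas are left to the appendix.

We end this introduction with a review of earlier work. The expansion of the self-force along a \textit{prescribed} smooth world line is classical \cite{L,N,Y,OR}. The factor $1+a\cdot\xi$, which turns the electromagnetic mass $\frac43q^{2}U/R$ into $q^{2}U/R$, is due to Fermi \cite{F}. Convergence of \textit{solutions} in the point limit was proved in the dipole approximation, where the self-force is linear, by Bambusi and Noja \cite{BN} and by Noja and Posilicano \cite{NP}. The nonlinear problem is discussed in \cite{B}, where the convergence is a hypothesis, and in \cite{M}; see chapter 6 of \cite{S} for an overview. To our knowledge the convergence has not been proved for any model with nonlinear self-interaction.

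Kunze and Spohn \cite{KS1,KS2} derived radiation reaction for Abraham's non-covariant charge with positive bare mass in slowly varying fields. Gralla, Harte and Wald \cite{GHW} derived it for families of bodies, assumed to exist, whose charge and mass vanish with the radius. In both regimes the reaction is a vanishing correction, whereas here it keeps its full size. For the covariant model, Appel and Kiessling \cite{AK} proved global existence for a spinning charge whose centre stays at rest. For rigid charges without self-interaction the retarded equations are solved on a half-line in \cite{BDD}; see also \cite{DH}. Physical solutions of LD were constructed by a fixed point argument in \cite{HS}. They need not be determined by position and velocity \cite{CDGS}, which is why (ii) is stated for subsequences.

\section{Preliminary results}\label{preliminary}

Constants denoted by $C$ depend only on $\varphi$. Those denoted by $C_{*}$ may also depend on the data of the theorem being proved. Neither kind depends on $R$, and $R\leq1$ throughout. The symbol $|\cdot|$ stands for the Euclidean norm, or the associated operator norm, in the laboratory frame. We set
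\[
\|a\|_{*}=\sup_{\tau}\,(1+|\tau|)^{2}|a(\tau)|.
\]
For $R=0$ we read $\varphi_{R}$ as the Dirac mass at $\xi=0$.

Let $\cM$ be the convolution algebra of real measures on $\RR$ with finite norm $\|\mu\|_{\cM}=\int(1+|s|)^{3}d|\mu|(s)$, and let $\delta_{0}$ be its unit. Convolution with $\mu$ has norm at most $\|\mu\|_{\cM}$ in $L^{1}$ and in each of the norms $\sup_{\tau}(d+|\tau|)^{n}|a(\tau)|$, $d\geq1$, $0\leq n\leq3$. We write $\mu_{R}$ for the image of $\mu$ under $s\mapsto Rs$.

Equation (\ref{frame}) reads $\dot\Lambda=\Lambda B(a)$, where $B(a)(y^{0},\mathbf{y})=(a\cdot\mathbf{y},\,y^{0}a)$. Since $|B(a)|=|a|$, Gronwall's inequality gives the following.

\begin{Lemma}\label{kinematics}
Let two motions have the same state $g^{\ini}$ at $\tau=0$ and satisfy $\|a\|_{L^{1}},\|\tilde a\|_{L^{1}}\leq L$. Put $I(\tau)=\big|\int_{0}^{\tau}|a-\tilde a|\,ds\big|$. Then
\[
|\Lambda|\leq|\Lambda^{\ini}|e^{L},\qquad|\Lambda-\tilde\Lambda|\leq|\Lambda^{\ini}|e^{2L}I(\tau),\qquad|z-\tilde z|\leq|\Lambda^{\ini}|e^{2L}|\tau|I(\tau).
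\]
\end{Lemma}

The next lemma shows that the self-interaction has a short memory.

\begin{Lemma}\label{tube}
Assume $R\|a\|_{\infty}\leq\frac14$. Then $Z$ is a $C^{1}$ diffeomorphism of $\RR\times\{|\xi|<R\}$ onto its image. If $Z(\tau',\xi')$ lies on the past light cone of $Z(\tau,\xi)$, then $0\leq\tau-\tau'\leq8R/3$.
\end{Lemma}
\prf By (\ref{body}), $Z$ has Jacobian $1+a\cdot\xi\geq\frac34$ and pulls the metric back to $-(1+a\cdot\xi)^{2}d\tau^{2}+d\xi^{2}$. Consider the inertial coordinates
\begin{equation}\label{coord}
y=\Lambda(\tau')^{-1}(x-z(\tau')).
\end{equation}
The time $y^{0}$ increases strictly along each timelike curve $Z(\cdot,\xi)$ and vanishes at the parameter $\tau'$. So at $x=Z(\tau,\xi)$ it has the sign of $\tau-\tau'$. This proves injectivity and the lower bound.

If $\tau-\tau'>8R/3$, then $\frac34(\tau-\tau')>|\xi-\xi'|$. The coordinate segment from $(\tau',\xi')$ to $(\tau,\xi)$ is then timelike, so its endpoints are not null separated. \prfe

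Let $W_{0}$ and $W_{l}$ be the smooth solutions of the free wave equation with Cauchy data $(0,4\pi\varphi)$ and $(0,4\pi\xi_{l}\varphi)$. For $\alpha\in\RR^{3}$ put $W(\alpha;y)=W_{0}(y)+\alpha_{l}W_{l}(y)$.

Let $\epsilon_{0},\dots,\epsilon_{3}$ be the standard basis of $\RR^{4}$. Given $\alpha\in L^{1}([0,3];\RR^{3})$, define the four-vectors $v_{\mu}(s)$ and $y(s,\xi)$ by
\begin{equation}\label{odes}
v_{\mu}'=B(\alpha)v_{\mu},\quad v_{\mu}(0)=\epsilon_{\mu},\qquad y'=B(\alpha)y+\epsilon_{0},\quad y(0,\xi)=(0,\xi).
\end{equation}
For $(\alpha^{\circ},\alpha)\in\RR^{3}\times L^{1}$ we set
\begin{equation}\label{S}
S_{k}(\alpha^{\circ},\alpha)=\int d\xi\,\varphi(\xi)(1+\alpha^{\circ}\cdot\xi)\int_{0}^{3}ds\,\big(v_{k}^{0}v_{0}^{\mu}-v_{0}^{0}v_{k}^{\mu}\big)\,\partial_{y^{\mu}}W\big(\alpha(s);y(s,\xi)\big).
\end{equation}

\begin{Lemma}\label{repself}
Assume $R\|a\|_{\infty}\leq\frac14$ and $q=1$. Then $F_{\ret}$ is continuous in the tube and
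\[
\int d\xi\,\varphi_{R}(1+a\cdot\xi)F_{\ret}\big|_{Z(\tau,\xi)}(e_{k},e_{0})=R^{-2}S_{k}\big(Ra(\tau),\,Ra(\tau-R\,\cdot)\big).
\]
\end{Lemma}
\prf By scaling we may take $R=1$. The kernel $\delta(t-|\mathbf{x}|)/|\mathbf{x}|$ of (\ref{ret}) is Lorentz invariant. We parametrize the source by $Z(\tau',\xi')$ and integrate over $\xi'$ in the coordinates (\ref{coord}). By Kirchhoff's formula, the slice $\tau'$ contributes $e_{0}(\tau')W(a(\tau');y)\,d\tau'$ if $y^{0}>0$, and nothing otherwise. Hence at $x=Z(\tau,\xi)$,
\[
A_{\ret}(x)=\int_{-\infty}^{\tau}d\tau'\,e_{0}(\tau')\,W\big(a(\tau');\Lambda(\tau')^{-1}(x-z(\tau'))\big).
\]

By lemma \ref{tube}, the integrand vanishes for $\tau'<\tau-8/3$ and $\tau$ is a $C^{1}$ function of $x$. The integrand also vanishes at $\tau'=\tau$, where $y^{0}=0$. So $A_{\ret}$ is $C^{1}$ in the tube and can be differentiated under the integral sign without boundary terms.

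In the coordinates (\ref{coord}) the integrand is the one-form $-W\,dy^{0}$. Its differential takes the value $v^{0}\partial_{v'}W-v'^{0}\partial_{v}W$ on a pair $(v,v')$. Finally, put $\tau'=\tau-s$ and $\alpha(s)=a(\tau-s)$. Then $v_{\mu}=\Lambda(\tau-s)^{-1}e_{\mu}(\tau)$ and the coordinates $y$ of $x$ solve (\ref{odes}). \prfe

In (\ref{S}) the acceleration is never evaluated at a retarded time which itself depends on the motion. For this reason no derivative of $a$ will be lost.

Outside the tube we use a different formula. The current is a superposition of point currents carried by the world lines $Z(\cdot,\xi)$. These have four-velocity $e_{0}$ and four-acceleration $b=a_{k}e_{k}/(1+a\cdot\xi)$. In particular $j$ is conserved. If $R\|a\|_{\infty}\leq\frac14$ and $a\in L^{1}$, all speeds are bounded away from one. Then $F_{\ret}$ is defined everywhere and solves the Maxwell equations. Off the closed tube it is the superposition of Li\'enard-Wiechert fields
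\begin{equation}\label{LW}
F_{\ret}(x)=q\int d\xi\,\varphi_{R}(\xi)\,\frac{\big[(1+\ell\cdot b)e_{0}+r\,b\big]\wedge\ell}{r^{3}},\qquad r=-\ell\cdot e_{0}.
\end{equation}
Here $e_{0}$ and $b$ are evaluated at the unique $\sigma$ for which $\ell=x-Z(\sigma,\xi)$ is null and future directed.

\section{Estimates on the self-force and uniqueness}\label{estimates}

Put $w(s)=\int\varphi\,W_{0}(s,\cdot)\,d\xi$ for $s\geq0$. By Kirchhoff's formula,
\begin{equation}\label{w}
\int_{0}^{\infty}w(s)\chi(s)\,ds=\iint\varphi(\xi)\varphi(\xi')\frac{\chi(|\xi-\xi'|)}{|\xi-\xi'|}\,d\xi d\xi'
\end{equation}
for continuous $\chi$. Thus $w$ is smooth, nonnegative and supported in $[0,2]$, with $\int w=2U$ and $\int sw=1$. Define the difference quotient
\[
\partial_{R}a(\tau)=\int_{0}^{2}w(s)\,\frac{a(\tau)-a(\tau-Rs)}{R}\,ds.
\]
We also need three measures:
\[
\kappa=1_{s\geq0}\Big(\int_{s}^{\infty}w\Big)ds,\qquad\mu=\delta_{0}+1_{[0,3]}\,ds,\qquad G^{0}=1_{s\leq0}\,e^{s}ds.
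\]
Here $\kappa$ is a probability measure with $(\kappa_{R}*a)'=\partial_{R}a$, and $G^{0}$ inverts $1-d/d\tau$ on bounded functions.

The analysis rests on the next two lemmas, which are proved in the appendix.

\begin{Lemma}\label{basic1}
The map $S:\RR^{3}\times L^{1}([0,3];\RR^{3})\to\RR^{3}$ is odd and smooth, with derivatives bounded on bounded sets. Its derivative at the origin is
\[
S'(0)(\alpha^{\circ},\alpha)=-U\alpha^{\circ}+\frac23\int_{0}^{2}w(s)\big(\alpha^{\circ}-\alpha(s)\big)ds.
\]
\end{Lemma}

\begin{Lemma}\label{basic2}
There are $\eta>0$ and a real measure $\nu$ with $\int e^{\eta|s|}d|\nu|<\infty$ such that
\begin{equation}\label{renewal}
a=\kappa_{R}*a+R\,\nu_{R}*\partial_{R}a
\end{equation}
for all bounded continuous $a$. For small $R$, the operator $1-\partial_{R}$ has a convolution inverse $G^{R}\in\cM$, and $\|G^{R}-G^{0}\|_{\cM}\leq CR$.
\end{Lemma}

The linear term in lemma \ref{basic1} is the classical memory term of a slowly moving charge (cf.\ \cite{S}), with Fermi's correction. The oddness of $S$ removes the quadratic term, which would otherwise be of order one as $R\to0$.

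For $R\geq0$ we write the external force, divided by $m$, as
\begin{equation}\label{E}
\cE^{R}_{k}[a](\tau)=\frac32\int d\xi\,\varphi_{R}(\xi)(1+a\cdot\xi)\,F_{\ext}\big|_{Z(\tau,\xi)}(e_{k},e_{0}).
\end{equation}

\begin{Proposition}\label{expansion}
For motions with $R\|a\|_{\infty}\leq\frac14$, \LM{} is equivalent to
\begin{equation}\label{reduced}
a-\partial_{R}a=\cE^{R}[a]+\cN^{R}[a].
\end{equation}
The map $\cN^{R}$ commutes with translations in $\tau$ and satisfies
\begin{align}
|\cN^{R}[a]|&\leq CR\,(\mu_{R}*|a|)^{3},\label{N1}\\
|\cN^{R}[a]-\cN^{R}[\tilde a]|&\leq CR\,(\|a\|_{\infty}+\|\tilde a\|_{\infty})^{2}\,\mu_{R}*|a-\tilde a|.\label{N2}
\end{align}
Moreover, along every such motion, and also for $R=0$,
\begin{equation}\label{impulse}
\|\cE^{R}[a]\|_{L^{1}}\leq5M.
\end{equation}
\end{Proposition}
\prf Let $X=(Ra(\tau),Ra(\tau-R\,\cdot))$. Its norm in $\RR^{3}\times L^{1}$ is $R\,\mu_{R}*|a|(\tau)\leq1$. Define
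\[
\cN^{R}[a](\tau)=\tfrac32R^{-2}\big(S(X)-S'(0)X\big).
\]
By lemmas \ref{repself} and \ref{basic1}, the self-force equals $-Ua/R+\frac23\partial_{R}a+\frac23\cN^{R}[a]$. Since $m_{b}+U/R=\frac23$, this gives (\ref{reduced}). As $S$ is odd, $S(0)=0$ and $S''(0)=0$. Hence $\|S'(X)-S'(0)\|\leq C\|X\|^{2}$ on the unit ball, which implies (\ref{N1}) and (\ref{N2}).

The covector $f=F_{\ext}(\cdot,e_{0})$ annihilates $e_{0}$. Therefore
\[
\sum_{k}f(e_{k})^{2}=f\cdot f\leq|f|^{2}\leq2|F_{\ext}|^{2}(e_{0}^{0})^{2}.
\]
Along $Z(\cdot,\xi)$ the laboratory time satisfies $dt=(1+a\cdot\xi)e_{0}^{0}\,d\tau$. It follows that
\[
\|\cE^{R}[a]\|_{L^{1}}\leq\tfrac32\sqrt2\,M\int(1+|t|)^{-2}dt\leq5M.
\]
\prfe

By lemma \ref{basic2}, for small $R$ equation (\ref{reduced}) is equivalent to
\begin{equation}\label{fixed}
a=\Phi^{R}(a):=G^{R}*\big(\cE^{R}[a]+\cN^{R}[a]\big).
\end{equation}
LD has the same form. Indeed $\ddot u-(\dot u\cdot\dot u)u=\dot a_{k}e_{k}$ by (\ref{frame}), so (\ref{LD}) reads $a-\dot a=\cE^{0}[a]$. In view of (\ref{impulse}), its physical solutions are the solutions of (\ref{fixed}) with $R=0$ and $\cN^{0}=0$. (For a related integral form of LD see \cite{IP}.)

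If $|a|$ is of order $1/R$, the bound (\ref{N1}) is of order $R^{-2}$. So $\cN^{R}$ is not obviously small for physical solutions. The next proposition deals with this difficulty.

\begin{Definition}
A positive measure $\fm$, depending on $R$, is \textnormal{short} if $\int e^{\eta|s|/R}d\fm(s)\leq C$.
\end{Definition}

The measures $\kappa_{R},\mu_{R},|\nu_{R}|$ are short, and so are sums and convolutions of short measures. Short measures are uniformly bounded in $\cM$. Below, $\fm$ denotes a short measure which may differ at each occurrence.

We shall twice iterate an inequality $0\leq f\leq h+\lambda*f$, in which $f$ is bounded and the measure $\lambda\geq0$ has mass at most $\frac12$. The result is $f\leq\sum_{n\geq0}\lambda^{*n}*h$.

\begin{Proposition}\label{apriori}
There is $\varepsilon=\varepsilon(\varphi)\in(0,\frac14]$ such that, if $R$ is small depending on $\varphi$ and $M$, every physical solution satisfies
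\[
|a|\leq\Gamma*|\cE^{R}[a]|
\]
for a positive measure $\Gamma$ with $\|\Gamma\|_{\cM}\leq C$.
\end{Proposition}
\prf For $R=0$ take $\Gamma=G^{0}$. Let $R>0$, write $\cE=\cE^{R}[a]$, $\cN=\cN^{R}[a]$, $h=\cE+\cN$, and put $\bar a=\kappa_{R}*a$. By (\ref{reduced}) and (\ref{renewal}),
\begin{equation}\label{split}
\bar a'=a-h,\qquad a=\bar a+R\,\nu_{R}*(a-h).
\end{equation}

Since $\mu_{R}*|a|\leq4\varepsilon/R$, (\ref{N1}) gives $R|\cN|\leq C\varepsilon^{2}\mu_{R}*|a|$. Hence
\[
|a|\leq|\bar a|+R\,\fm*|\cE|+(R+\varepsilon^{2})\,\fm*|a|.
\]
For small $R$ and $\varepsilon$, iteration yields
\begin{equation}\label{abara}
|a|\leq\mu_{R}*|a|\leq\fm*|\bar a|+R\,\fm*|\cE|.
\end{equation}
For nonnegative numbers, $x\leq\min(x_{1}+x_{2},x_{3})$ implies $x^{3}\leq8x_{1}^{3}+2x_{3}^{2}x_{2}$. We apply this to $x=\mu_{R}*|a|$, with $x_{3}=4\varepsilon/R$, and obtain
\begin{equation}\label{N3}
|\cN|\leq CR\,(\fm*|\bar a|)^{3}+\fm*|\cE|.
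\end{equation}

Now let $P(\tau)=\sup_{s}e^{-\eta|s|/3R}|\bar a(\tau-s)|$. Then $|\bar a|\leq P\leq\varepsilon/R$ and $P(\tau-s)\leq e^{\eta|s|/3R}P(\tau)$. In particular $\fm*P\leq CP$ and $\fm*P^{3}\leq CP^{3}$. By (\ref{split}) we have $\bar a'-\bar a=R\nu_{R}*(a-h)-h$, so (\ref{abara}) and (\ref{N3}) give
\begin{equation}\label{ode}
|\bar a'-\bar a|\leq CR(P+P^{3})+\fm*|\cE|.
\end{equation}
By (\ref{impulse}), the last term has integral at most $CM$.

We use (\ref{ode}) first to compare $P$ with $|\bar a|$. It implies $|\bar a'|\leq C(1+\varepsilon^{2}/R)P+\fm*|\cE|$. Integrating between $\tau$ and $\tau-s$,
\[
|\bar a(\tau-s)|\leq|\bar a(\tau)|+CM+C(R+\varepsilon^{2})\,e^{\eta|s|/3R}P(\tau).
\]
Multiply by $e^{-\eta|s|/3R}$ and take the supremum over $s$. For small $R$ and $\varepsilon$ we find $P\leq2|\bar a|+CM$. At this point $\varepsilon$ is fixed.

Next we integrate (\ref{ode}) backwards from $+\infty$. Since $\bar a$ is bounded,
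\[
\bar a(\tau)=\int_{\tau}^{\infty}e^{\tau-s}(\bar a-\bar a')(s)\,ds.
\]
Hence $p(\tau)=\sup_{s\geq\tau}|\bar a(s)|$ satisfies
\[
p\leq C_{1}M+CR\big[(p+M)+(p+M)^{3}\big],\qquad C_{1}=C_{1}(\varphi).
\]
If $R$ is small depending on $M$, this excludes the value $p=C_{1}M+1$. But $p$ is continuous and tends to zero at $+\infty$, because the solution is physical. Thus $|\bar a|\leq C_{1}M+1$ everywhere.

Inserting this bound and $|\bar a|\leq\kappa_{R}*|a|$ into (\ref{N3}), we get
\[
|\cN|\leq CR(M+1)^{2}\,\fm*|a|+\fm*|\cE|.
\]
By (\ref{fixed}),
\[
|a|\leq|G^{R}|*\fm*|\cE|+CR(M+1)^{2}\,|G^{R}|*\fm*|a|.
\]
For small $R$ the last kernel has norm at most $\frac12$ in $\cM$, and a second iteration proves the claim. \prfe

We can now confine all physical solutions to a set which does not depend on $R$. Let $C_{0}=C_{0}(\varphi)$ bound $\|\Gamma\|_{\cM}$ and $\|G^{R}\|_{\cM}$, and put $L_{0}=5MC_{0}+1$. Consider a motion with $g(0)=g^{\ini}$, $\|a\|_{L^{1}}\leq L_{0}$ and $R\|a\|_{\infty}\leq\frac14$. By lemma \ref{kinematics}, $|\Lambda|\leq C_{*}$. Since $dt/d\tau\geq\frac34$ along $Z(\cdot,\xi)$, (\ref{decay}) gives
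\begin{equation}\label{decaytau}
|D^{n}F_{\ext}(Z(\tau,\xi))|\leq C_{*}(1+|\tau|)^{-2-n},\qquad|\xi|\leq R.
\end{equation}
Hence $\|\cE^{R}[a]\|_{*}\leq L_{1}$ for some $L_{1}=L_{1}(\varphi,M,g^{\ini})$. Define
\[
\cB=\{a\in C^{0}(\RR;\RR^{3}):\ \|a\|_{L^{1}}\leq L_{0},\ \|a\|_{*}\leq C_{0}L_{1}+1\}.
\]

For small $R$ we have $R\|a\|_{\infty}\leq\varepsilon$ on $\cB$. By (\ref{N1}), $\cN^{R}[a]$ is at most $C_{*}R$ in both norms, so $\Phi^{R}(\cB)\subset\cB$. By proposition \ref{apriori}, \textit{the physical solutions are exactly the fixed points of $\Phi^{R}$ in $\cB$}. This includes the case $R=0$.

\begin{Lemma}\label{lipschitz}
Let $a,\tilde a\in\cB$ and $\delta a=a-\tilde a$. With $I$ as in lemma \ref{kinematics},
\begin{equation}\label{deltaE}
|\cE^{R}[a]-\cE^{R}[\tilde a]|(\tau)\leq C_{*}(1+|\tau|)^{-2}\big(I(\tau)+R|\delta a(\tau)|\big).
\end{equation}
In the norm $\|\cdot\|_{*}$, the map $\Phi^{R}-\Phi^{0}$ is bounded by $C_{*}R$ on $\cB$ and has Lipschitz constant at most $C_{*}R$.
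\end{Lemma}
\prf The segment $\tilde a+\theta\,\delta a$, $0\leq\theta\leq1$, lies in $\cB$. Along it, lemma \ref{kinematics} gives
\[
|\partial_{\theta}\Lambda|+|\partial_{\theta}\partial_{\xi}Z|\leq C_{*}I,\qquad|\partial_{\theta}Z|\leq C_{*}(1+|\tau|)I,\qquad|\partial_{\xi}Z|\leq C_{*}.
\]
Let $H(\theta,\xi)$ be the factor multiplying $\varphi_{R}$ in (\ref{E}). By (\ref{decaytau}) and the chain rule,
\begin{align*}
(1+|\tau|)^{2}|\partial_{\theta}H|&\leq C_{*}(I+|\xi||\delta a|),\\
(1+|\tau|)^{2}|\partial_{\xi}H|&\leq C_{*},\\
(1+|\tau|)^{2}|\partial_{\theta}\partial_{\xi}H|&\leq C_{*}(I+|\delta a|).
\end{align*}
The first line proves (\ref{deltaE}). The other two show that $\cE^{R}-\cE^{0}$ has size and Lipschitz constant at most $C_{*}R$. The same holds for $\cN^{R}$, by (\ref{N1}) and (\ref{N2}). It remains to apply lemma \ref{basic2} to
\[
\Phi^{R}-\Phi^{0}=(G^{R}-G^{0})*\cE^{0}+G^{R}*(\cE^{R}-\cE^{0}+\cN^{R}).
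\]
\prfe

The uniqueness part of theorem \ref{main} follows from a stability estimate for LD.

\begin{Proposition}\label{unique}
Under either hypothesis of theorem \ref{main}(iii), all $a,\tilde a\in\cB$ satisfy
\begin{equation}\label{stab}
\|a-\tilde a\|_{*}\leq C_{*}\big\|(a-\Phi^{0}(a))-(\tilde a-\Phi^{0}(\tilde a))\big\|_{*}.
\end{equation}
Consequently, for small $R\geq0$ there is at most one physical solution.
\end{Proposition}
\prf Write $\delta a=f+G^{0}*\delta\cE$, where $\delta\cE=\cE^{0}[a]-\cE^{0}[\tilde a]$ and $f$ is the function on the right of (\ref{stab}). By (\ref{deltaE}), it suffices to show that $\|\delta a\|_{L^{1}}\leq C_{*}\|f\|_{L^{1}}$.

Since $G^{0}$ is a probability measure on $(-\infty,0]$, the function $Y(\tau)=\int_{\tau}^{\infty}|\delta a|$ satisfies
\begin{equation}\label{Y}
Y(\tau)\leq\|f\|_{L^{1}}+\int_{\tau}^{\infty}|\delta\cE|\,ds.
\end{equation}

Suppose first that $M$ is small. For $R=0$ and $M\leq1$, the constant in (\ref{deltaE}) is $M$ times a constant depending only on $\varphi$ and $g^{\ini}$. So $\|\delta\cE\|_{L^{1}}\leq\frac12\|\delta a\|_{L^{1}}$, and the claim follows from (\ref{Y}).

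Suppose now that $t^{\ini}$ is large. For $\tau\geq0$ the centre has laboratory time at least $t^{\ini}+\tau$. The proof of (\ref{deltaE}) then gives
\[
|\delta\cE(\tau)|\leq C'(t^{\ini}+\tau)^{-2}\,Y(0),\qquad\tau\geq0,
\]
where $C'$ depends only on $\varphi$, $M$ and a bound for $|\Lambda^{\ini}|$. If $t^{\ini}\geq2C'$, (\ref{Y}) yields $Y(0)\leq2\|f\|_{L^{1}}$. For $\tau\leq0$ we have $I\leq Y$, and therefore
\[
Y(\tau)\leq2\|f\|_{L^{1}}+C_{*}\int_{\tau}^{0}(1+|s|)^{-2}Y(s)\,ds.
\]
Gronwall's inequality completes the proof of (\ref{stab}).

If $a$ and $\tilde a$ are fixed points of $\Phi^{R}$, then (\ref{stab}) and lemma \ref{lipschitz} give $\|\delta a\|_{*}\leq C_{*}R\|\delta a\|_{*}$. Hence $a=\tilde a$ for small $R$. \prfe

\section{Proof of existence and convergence}\label{existence}

The first two steps complete the proof of theorem \ref{main}. The third proves theorem \ref{several}.

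\subsection*{Step 1: Existence for one charge}

Let $a\in\cB$ be Lipschitz. Differentiating (\ref{E}) and using (\ref{decaytau}), we find $\Lip\cE^{R}[a]\leq C_{*}(1+R\Lip a)$. Applying (\ref{N2}) to $a$ and its translates, we find $\Lip\cN^{R}[a]\leq C_{*}R\Lip a$. Hence
\[
\Lip\Phi^{R}(a)\leq L_{2}(1+R\Lip a),
\]
with $L_{2}$ independent of $R$. If $2L_{2}R\leq1$, then $\Phi^{R}$ maps the convex set
\[
\cK=\{a\in\cB:\ \Lip a\leq2L_{2}\}
\]
into itself.

This set is compact in $L^{1}$, by the Arzel\`a-Ascoli theorem and the uniform decay of its elements. By (\ref{N2}) and (\ref{deltaE}), $\Phi^{R}$ is continuous on $\cK$ in the $L^{1}$ norm. Schauder's theorem gives a fixed point, which is a physical solution. Since all physical solutions lie in $\cB$, (i) is proved.

\subsection*{Step 2: The limit $R\to0$}

Let $a^{R}$ be physical solutions. By lemma \ref{lipschitz},
\begin{equation}\label{defect}
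\|a^{R}-\Phi^{0}(a^{R})\|_{*}\leq C_{*}R.
\end{equation}
The functions $\Phi^{0}(a^{R})$ belong to $\cB$, and their derivatives $\Phi^{0}(a^{R})-\cE^{0}[a^{R}]$ are uniformly bounded. So along a subsequence they converge in $L^{1}$ to some $a^{0}\in\cB$. By (\ref{defect}), also $a^{R}\to a^{0}$ in $L^{1}$.

By (\ref{deltaE}), $\Phi^{0}(a^{R})\to\Phi^{0}(a^{0})$ in the norm $\|\cdot\|_{*}$. Using (\ref{defect}) once more, we conclude that $a^{0}=\Phi^{0}(a^{0})$ and $\|a^{R}-a^{0}\|_{*}\to0$. This proves (ii).

Under the hypotheses of (iii), the rate (\ref{rate}) follows by inserting (\ref{defect}) into (\ref{stab}).

Finally, take any physical solution of LD. By (\ref{impulse}) it satisfies $\|a\|_{L^{1}}\leq5M$, so $\Lambda$ is bounded along it. Move the origin of proper time to a sufficiently late point of its world line, and let $g^{\ini}$ be the state there. Then (iii) applies, and by uniqueness $a^{0}$ is the given solution. The proof of theorem \ref{main} is complete. \prfe

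\begin{Corollary}\label{fields}
Along any sequence as in theorem \ref{main}(ii), $F_{\ret}$ converges to the Li\'enard-Wiechert field of the limit, locally uniformly off its world line. None of these fields carries energy in from past null infinity.
\end{Corollary}
\prf The accelerations, frames and retarded times in (\ref{LW}) converge locally uniformly. This gives the first claim.

For the second, let $|\mathbf{x}|\to\infty$ with $t+|\mathbf{x}|$ bounded. Since the speeds are bounded away from one, $|\ell|$, $r$ and $|\sigma|$ are all comparable with $|\mathbf{x}|$. By (\ref{LW}) and (i), $F_{\ret}=O(|\mathbf{x}|^{-2})$. So the Poynting flux through the sphere of radius $|\mathbf{x}|$ tends to zero, which is the condition used in \cite{C}. \prfe

\begin{Corollary}\label{static}
Replace (\ref{decay}) by $|D^{n}F_{\ext}|\leq M(1+|\mathbf{x}|)^{-2-n}$, $n=0,1,2$. Let $z=(t,\mathbf{z})$ be a physical solution of LD with $\liminf_{|t|\to\infty}|\mathbf{z}|/|t|>0$. Then $z$ is the limit of physical solutions of \LM, with the rate (\ref{rate}).
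\end{Corollary}
\prf Put $\vartheta=(1+|\mathbf{x}|^{2})^{1/2}(1+t^{2})^{-1/2}$. On the world line, $\vartheta\geq3\vartheta_{0}$ for some $\vartheta_{0}>0$. Multiply $F_{\ext}$ by a smooth function of $\vartheta$ which vanishes for $\vartheta\leq\vartheta_{0}$ and equals one for $\vartheta\geq2\vartheta_{0}$. The new field satisfies (\ref{decay}) with a larger $M$, and $z$ is a physical solution for it.

The approximating motions given by theorem \ref{main} satisfy $|Z^{R}(\tau,\xi)-z(\tau)|\leq C_{*}R(1+|\tau|)$. For small $R$ their tubes therefore stay in $\{\vartheta\geq2\vartheta_{0}\}$, where the field was not changed. \prfe

\subsection*{Step 3: Several charges}

Put $\tau_{i}=2q_{i}^{2}/3m_{i}$. As in proposition \ref{expansion}, the equations are
\[
a_{i}-\tau_{i}\partial_{R}a_{i}=\sum_{j\neq i}\cE_{ij}^{R}[a]+\tau_{i}\cN^{R}[a_{i}],
\]
where $\cE^{R}_{ij}$ is the force exerted by $j$ on $i$, divided by $m_{i}$. The inverse $G_{i}^{R}$ of $1-\tau_{i}\partial_{R}$ is the image of $G^{R/\tau_{i}}$ under $s\mapsto\tau_{i}s$. So $\|G_{i}^{R}-G_{i}^{0}\|_{\cM}\leq C_{*}R$, and we must find the fixed points of
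\[
\Phi_{i}^{R}(a)=G_{i}^{R}*\Big(\sum_{j\neq i}\cE_{ij}^{R}[a]+\tau_{i}\cN^{R}[a_{i}]\Big).
\]

Let $\varrho(\tau)=d+|\tau|$. Let $\cK_{d}$ be the convex set defined by (\ref{class}), which is complete in the norm $\|a\|_{d}=\max_{i}\sup\varrho^{2}|a_{i}|$. We take $K\geq1$, $d/K$ large and $R$ small. Then
\begin{equation}\label{small}
|a_{i}|\leq\varrho^{-1},\qquad|\dot a_{i}|\leq\varrho^{-2},\qquad\|a_{i}\|_{L^{1}}\leq2K/d,
\end{equation}
and the constants $C_{*}$ below depend on neither $K$ nor $d$.

We begin with the geometry. By lemma \ref{kinematics},
\[
|Z_{i}(\tau,\xi)-d\,z_{i}^{\ini}-\tau u_{i}^{\ini}|\leq C_{*}K\varrho(\tau)/d.
\]
By hypothesis, $z_{i}^{\ini}-z_{j}^{\ini}$, $u_{i}^{\ini}$ and $u_{j}^{\ini}$ are linearly independent. Hence the length of $\ell=Z_{i}(\tau,\xi)-Z_{j}(\sigma,\xi')$ is comparable with $d+|\tau|+|\sigma|$. In particular the tubes are disjoint.

If $|\sigma|/\varrho(\tau)$ is large, then $\ell/\sigma$ is close to $-u_{j}^{\ini}$, so $\ell$ is timelike. The same argument applies with $i$ and $j$ exchanged. Thus, when $\ell$ is null and future directed, the quantities $|\ell|$, $r$, $\varrho(\sigma)$ and $\varrho=\varrho(\tau)$ are all comparable.

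By (\ref{LW}), $\cE^{R}_{ij}[a](\tau)$ is the average with weight $\varphi_{R}(\xi)\varphi_{R}(\xi')$ of
\[
J=(1+a_{i}(\tau)\cdot\xi)\Big[\Psi_{2}+\Psi_{1}\frac{a_{j}(\sigma)}{1+a_{j}(\sigma)\cdot\xi'}\Big].
\]
Here $\sigma$ is the retarded time, and $\Psi_{n}=\Psi_{n}(\ell,\Lambda_{i}(\tau),\Lambda_{j}(\sigma))$ is smooth for $r>0$ and homogeneous of degree $-n$ in $\ell$. So $|J|\leq C_{*}\varrho^{-2}$.

Suppose that the arguments of $J$ depend on a parameter $\theta$. Suppose also that for both charges, at fixed $\sigma$,
\begin{equation}\label{variation}
|\partial_{\theta}Z|+|\partial_{\theta}\xi|+|\partial_{\theta}\xi'|\leq\lambda\varrho,\qquad|\partial_{\theta}\Lambda|\leq\lambda,\qquad|\partial_{\theta}a|\leq\lambda/\varrho.
\end{equation}
Differentiating $\ell\cdot\ell=0$ gives $|d\sigma/d\theta|\leq C_{*}\lambda\varrho$. By (\ref{small}), the total derivatives of $\ell$, $\Lambda_{j}(\sigma)$ and $a_{j}(\sigma)$ are then at most $C_{*}\lambda\varrho$, $C_{*}\lambda$ and $C_{*}\lambda/\varrho$ respectively. Therefore $J$ is locally Lipschitz in $\theta$ and
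\[
|dJ/d\theta|\leq C_{*}\lambda\varrho^{-2}\quad\text{a.e.}
\]

Condition (\ref{variation}) holds in three cases:
\begin{itemize}
\item for $\theta=\tau$, with $\lambda=C_{*}/\varrho$;
\item along the segment from $\tilde a$ to $a$ in $\cK_{d}$, with $\lambda=C_{*}\|a-\tilde a\|_{d}/d$, by lemma \ref{kinematics};
\item along the segment from $(0,0)$ to $(\xi,\xi')$, with $\lambda=C_{*}R/d$.
\end{itemize}
We obtain, in the same order,
\begin{gather*}
\varrho^{2}|\cE_{ij}^{R}[a]|+\varrho^{3}\big|\tfrac{d}{d\tau}\cE_{ij}^{R}[a]\big|\leq C_{*},\\
\|\cE_{ij}^{R}[a]-\cE_{ij}^{R}[\tilde a]\|_{d}\leq\frac{C_{*}}{d}\|a-\tilde a\|_{d},\qquad
\|\cE_{ij}^{R}[a]-\cE_{ij}^{0}[a]\|_{d}\leq C_{*}R.
\end{gather*}
The same bounds hold for $\cN^{R}[a_{i}]$. This follows from (\ref{N1}), (\ref{N2}) and translation invariance, because $\|a_{i}\|_{\infty}^{2}\leq d^{-2}$ and $K\leq d$.

After convolution with $G_{i}^{R}$, we see that $\Phi^{R}(a)$ satisfies (\ref{class}) with a constant independent of $K$ and $d$. Choose $K$ larger than this constant, and then $d_{0}$ large. For $d\geq d_{0}$, $\Phi^{R}$ maps $\cK_{d}$ into itself with Lipschitz constant at most $\frac12$. It therefore has a unique fixed point $a^{R}$, and
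\[
\|a^{R}-a^{0}\|_{d}\leq2\|\Phi^{R}(a^{0})-\Phi^{0}(a^{0})\|_{d}\leq C_{*}R.
\]
This proves theorem \ref{several}. \prfe

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\subsection*{Proof of lemma \ref{basic1}}

\subsubsection*{Smoothness}
The solutions of (\ref{odes}) are the sums of their Picard series. The term of degree $n$ in $\alpha$ is bounded by $C\|\alpha\|_{L^{1}}^{n}/n!$. So $\alpha\mapsto(v_{\mu},y)$ is an entire map from $L^{1}$ to the continuous functions of $(s,\xi)\in[0,3]\times\{|\xi|\leq1\}$, with derivatives bounded on bounded sets.

Composition with the smooth functions $\partial W_{0}$ and $\partial W_{l}$ preserves smoothness and these bounds. Apart from this dependence, (\ref{S}) is affine in $\alpha^{\circ}$ and in $\alpha(s)$. Hence $S$ is smooth, with derivatives bounded on bounded sets.

\subsubsection*{Oddness}
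Let $\Pi(y^{0},\mathbf{y})=(y^{0},-\mathbf{y})$. Then $B(-\alpha)=\Pi B(\alpha)\Pi$ and $W(-\alpha;\Pi y)=W(\alpha;y)$. Changing the signs of $\alpha^{\circ}$, $\alpha$ and $\xi$ therefore replaces $(y,v_{0},v_{k})$ by $(\Pi y,\Pi v_{0},-\Pi v_{k})$. This reverses the sign of the integrand in (\ref{S}).

\subsubsection*{The linear term}
Put $V(s)=\int_{0}^{s}\alpha(\sigma)d\sigma$ and $X(s)=\int_{0}^{s}\sigma\alpha(\sigma)d\sigma$. Up to second order terms,
\[
v_{0}=(1,V),\qquad v_{k}=V_{k}\epsilon_{0}+\epsilon_{k},\qquad y=(s+V\cdot\xi,\ \xi+X).
\]
To the same order, the differential operator in (\ref{S}) is $-\partial_{k}$. Hence the linear part of $S_{k}$ is
\begin{equation}\label{lin}
-\int_{0}^{3}ds\int d\xi\,\varphi\,\big[(\alpha^{\circ}\cdot\xi)\partial_{k}W_{0}+(V\cdot\xi)\partial_{s}\partial_{k}W_{0}+X_{l}\partial_{l}\partial_{k}W_{0}+\alpha_{l}\partial_{k}W_{l}\big](s,\xi).
\end{equation}

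By rotational symmetry, $\int\varphi\,\xi_{l}\,\partial_{k}W_{0}\,d\xi=\beta(s)\delta_{kl}$, where $\beta$ is smooth and vanishes for $s\geq2$. The wave propagator is symmetric and commutes with derivatives. Using also the wave equation, we get
\[
\int\varphi\,\partial_{k}W_{l}\,d\xi=-\beta\,\delta_{kl},\qquad\int\varphi\,\partial_{l}\partial_{k}W_{0}\,d\xi=\tfrac13w''\delta_{kl}.
\]
Since $V(0)=X(0)=0$, an integration by parts turns (\ref{lin}) into
\begin{equation}\label{lin2}
-\int_{0}^{3}\big[\alpha^{\circ}\beta+V\beta'+\tfrac13Xw''-\alpha\beta\big]ds=-\alpha^{\circ}\int_{0}^{3}\beta\,ds+\int_{0}^{3}\big(2\beta+\tfrac13sw'\big)\alpha\,ds.
\end{equation}

To find $\beta$, take $\chi\in C_{0}^{\infty}(0,\infty)$ and put $\rho=|\xi-\xi'|$. By Kirchhoff's formula,
\[
3\int\chi\beta\,ds=\iint\varphi(\xi)\varphi(\xi')\,\frac{\xi\cdot(\xi-\xi')}{\rho}\Big(\frac{\chi(\rho)}{\rho}\Big)'d\xi d\xi'.
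\]
Symmetrizing in $\xi,\xi'$ replaces $\xi\cdot(\xi-\xi')$ by $\rho^{2}/2$. By (\ref{w}), the right hand side then equals $\frac12\int w\,(s\chi'-\chi)\,ds$. Therefore $6\beta=-2w-sw'$.

It follows that $\int\beta=-U/3$ and $2\beta+\frac13sw'=-\frac23w$. So (\ref{lin2}) equals $\frac13U\alpha^{\circ}-\frac23\int w\alpha$. Since $\int w=2U$, this is the stated formula. \prfe

\subsection*{Proof of lemma \ref{basic2}}

The first part is the classical decomposition of a renewal measure (cf.\ \cite{St}); we include the short argument. Write $\hat\nu(\zeta)=\int e^{-\zeta s}d\nu(s)$, and consider the entire function
\[
\psi(\zeta)=\int_{0}^{2}w(s)(1-e^{-\zeta s})\,ds.
\]
Then $\hat\kappa(\zeta)=\psi(\zeta)/\zeta$, and $\partial_{R}$ is convolution with a measure whose transform is $\psi(R\zeta)/R$.

We have $\psi(0)=0$ and $\psi'(0)=1$. For real $\omega\neq0$,
\[
\operatorname{Re}\psi(i\omega)=\int w(s)(1-\cos\omega s)\,ds>0.
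\]
Moreover $\psi(\zeta)=2U+O(|\zeta|^{-1})$ for $|\operatorname{Re}\zeta|\leq1$. So for some $\eta\in(0,\frac13)$ the only zero of $\psi$ in $|\operatorname{Re}\zeta|\leq3\eta$ is the simple zero at the origin.

In this strip the function $1/\psi(\zeta)-1/\zeta-1/(2U)$ is holomorphic and $O((1+|\zeta|)^{-1})$. By the Paley-Wiener theorem it is the transform of a real function $f$ with $e^{2\eta|s|}f\in L^{2}$. Hence $e^{\eta|s|}f\in L^{1}$. The measure $\nu=\delta_{0}/(2U)+f\,ds$ satisfies
\begin{equation}\label{nu}
\hat\nu=\frac1\psi-\frac1\zeta,\qquad\text{that is,}\qquad\hat\kappa+\hat\nu\,\psi=1.
\end{equation}
This is (\ref{renewal}).

Now let $Q=R\,\nu_{R}*(G^{0}-\delta_{0})$, so that $\|Q\|_{\cM}\leq CR$. On the imaginary axis $\hat G^{0}(\zeta)=1/(1-\zeta)$, and (\ref{nu}) gives
\[
\frac{\psi(R\zeta)}{R}\,(\hat G^{0}+\hat Q)=\frac{\psi(R\zeta)}{R}\cdot\frac{1+R\zeta\,\hat\nu(R\zeta)}{1-\zeta}=\frac{\zeta}{1-\zeta}=\hat G^{0}-1.
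\]
Thus $(1-\partial_{R})(G^{0}+Q)=\delta_{0}+Q$. For small $R$ the right hand side is invertible in $\cM$ by a Neumann series. The required inverse is
\[
G^{R}=(G^{0}+Q)*(\delta_{0}+Q)^{-1},
\]
and $\|G^{R}-G^{0}\|_{\cM}\leq CR$. \prfe

\begin{thebibliography}{99}

\bibitem{AK} W. Appel, M. K.-H. Kiessling: Scattering and radiation damping in gyroscopic Lorentz electrodynamics. Lett. Math. Phys. \textbf{60}, 31--46 (2002)

\bibitem{B} D. Bambusi: A proof of the Lorentz-Dirac equation for charged point particles. Preprint (1996)

\bibitem{BN} D. Bambusi, D. Noja: On classical electrodynamics of point particles and mass renormalization: some preliminary results. Lett. Math. Phys. \textbf{37}, 449--460 (1996)

\bibitem{BDD} G. Bauer, D.-A. Deckert, D. D\"urr: On the existence of dynamics of Wheeler-Feynman electromagnetism. arXiv:1009.3103

\bibitem{C} S. Calogero: Global small solutions of the Vlasov-Maxwell system in the absence of incoming radiation. Indiana Univ. Math. J. \textbf{53} (2004)

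\bibitem{CDGS} A. Carati, P. Delzanno, L. Galgani, J. Sassarini: Nonuniqueness properties of the physical solutions of the Lorentz-Dirac equation. Nonlinearity \textbf{8}, 65--79 (1995)

\bibitem{DH} D.-A. Deckert, V. Hartenstein: On the initial value formulation of classical electrodynamics. arXiv:1602.04685

\bibitem{D} P. A. M. Dirac: Classical theory of radiating electrons. Proc. Roy. Soc. London A \textbf{167}, 148--169 (1938)

\bibitem{F} E. Fermi: \"Uber einen Widerspruch zwischen der elektrodynamischen und der relativistischen Theorie der elektromagnetischen Masse. Phys. Z. \textbf{23}, 340--344 (1922)

\bibitem{GHW} S. E. Gralla, A. I. Harte, R. M. Wald: Rigorous derivation of electromagnetic self-force. Phys. Rev. D \textbf{80}, 024031 (2009)

\bibitem{HS} J. K. Hale, A. P. Stokes: Some physical solutions of Dirac-type equations. J. Math. Phys. \textbf{3}, 70--74 (1962)

\bibitem{IP} M. Ibison, H. E. Puthoff: Relativistic integro-differential form of the Lorentz-Dirac equation in 3D without runaways. J. Phys. A \textbf{34}, 3421--3428 (2001)

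\bibitem{KS1} M. Kunze, H. Spohn: Radiation reaction and center manifolds. SIAM J. Math. Anal. \textbf{32}, 30--53 (2000)

\bibitem{KS2} M. Kunze, H. Spohn: Post-Coulombian dynamics at order $c^{-3}$. J. Nonlinear Sci. \textbf{11}, 321--396 (2001)

\bibitem{L} H. A. Lorentz: \textit{The Theory of Electrons}. Teubner, Leipzig (1909)

\bibitem{M} M. Marino: Classical electrodynamics of point charges. Ann. Phys. \textbf{301}, 85--127 (2002)

\bibitem{N} J. S. Nodvik: A covariant formulation of classical electrodynamics for charges of finite extension. Ann. Phys. \textbf{28}, 225--319 (1964)

\bibitem{NP} D. Noja, A. Posilicano: On the point limit of the Pauli-Fierz model. Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{71}, 425--457 (1999)

\bibitem{OR} A. Ori, E. Rosenthal: Calculation of the self force using the extended-object approach. J. Math. Phys. \textbf{45}, 2347--2364 (2004)

\bibitem{S} H. Spohn: \textit{Dynamics of Charged Particles and Their Radiation Field}. Cambridge University Press (2004)

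\bibitem{St} C. Stone: On moment generating functions and renewal theory. Ann. Math. Statist. \textbf{36}, 1298--1301 (1965)

\bibitem{Y} A. D. Yaghjian: \textit{Relativistic Dynamics of a Charged Sphere}. Springer, Berlin (1992)

\end{thebibliography}

\end{document}
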